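\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\mx}{\mathtt M}
\newcommand{\jx}{\mathtt J}
\newcommand{\C}{\mathscr C}
\newcommand{\RP}{\mathscr{RP}}
\newcommand{\V}{\mathcal V}
\newcommand{\emp}{\varnothing}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Mullineux's algorithm in the Verlinde category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>2$. The irreducible modules for the symmetric group $S_d$ can be labeled as $D^\lambda$ by $p$-regular partitions, or as $D_\lambda=D^{\lambda'}\otimes\sgn$ by restricted partitions, those with $\lambda_i-\lambda_{i+1}<p$ for all $i$. Mullineux \cite{M} conjectured that $D_\lambda\otimes\sgn\cong D_{\mx(\lambda)}$ for an explicit involution $\mx$, and this was settled by Kleshchev and Ford \cite{K2,FK}. Brundan and Kujawa \cite{BKu} later derived it from the supergroup $GL(m|n)$, arriving at Xu's form \cite{X} of the algorithm. By the same method they classified the irreducible polynomial representations of $GL(m|n)$, a modular version of the hook theorem of Berele and Regev \cite{BR}.

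Both theorems of \cite{BKu} concern modules induced from trivial and sign representations. In characteristic $p$, these are just the first and the last of $p-1$ families. For $1\le a\le p-1$ let
$$
\C_a=\{\mu=(\mu_1\ge\dots\ge\mu_a\ge0)\mid \mu_1-\mu_a\le p-a\}.
$$
The $D^\mu$ with $\mu\in\C_a$ are the completely splittable modules of Kleshchev and Mathieu \cite{K3,Ma}. They are trivial for $a=1$ and sign modules for $a=p-1$. A \emph{type} is a sequence $\ba=(a_1,\dots,a_r)$ with $1\le a_i\le p-1$, and a \emph{weight} of type $\ba$ is a tuple $\bmu=(\mu^1,\dots,\mu^r)$ with $\mu^i\in\C_{a_i}$. Let $M^\bmu$ be the module induced from the module $D^{\mu^1}\boxtimes\dots\boxtimes D^{\mu^r}$ for a Young subgroup.

Our aim is to extend both theorems to all types. We define explicit operators $\jx_1,\dots,\jx_{p-1}$ on restricted partitions, where $\jx_1$ removes the first row and $\jx_{p-1}$ is Xu's operator. Theorem~\ref{mull} shows that the projective cover of $D_\lambda$ is a summand of some $M^\bmu$ of type $\ba$ if and only if
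$$
\jx_{a_r}\cdots\jx_{a_1}(\lambda)=\emp,
$$
and that the pieces removed along the way form the highest such $\bmu$. So every sufficiently long type gives a labeling of the irreducible $kS_d$-modules, and all the transitions between these labelings are explicit. The Mullineux conjecture is the case $\ba=(p-1,\dots,p-1)$. Theorem~\ref{hook} then classifies the irreducible polynomial representations of $GL(X)$, for every object $X$ of the Verlinde category $\Ver_p$ and every ordering of its simple summands. The classification in \cite{BKu} is the case $\ba=(1^m,(p-1)^n)$.

In characteristic $0$ the hook theorem also lists the irreducible $S_d$-modules that occur in tensor space. In characteristic $p$ this is a separate problem, which is not treated in \cite{BKu}. We solve it for all types in Theorem~\ref{factors}. For instance, put $N=m+n(p-1)$. Then $D^\lambda$ is a composition factor of $(k^{m|n})^{\otimes d}$ if and only if $\lambda$ has at most $N$ parts and all but at most $m$ of the numbers $\lambda_i-i$ $(1\le i\le N)$ can be covered by $n$ intervals of $p$ consecutive integers. To get this, we prove Cooper's conjecture \cite{Co} on the support varieties of tilting modules for general linear groups, in all characteristics (Theorem~\ref{cooper}). It extends a conjecture of Humphreys. It was known for $p=2$ and for some families of weights \cite{Co}, and for $p$ greater than the Coxeter number by Hardesty \cite{H}; see \cite{AH} for other groups in that range. Small primes cannot be avoided here, as $N\ge p$ once $m,n\ge1$.

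The groups $GL(X)$ were studied by Venkatesh \cite{V}. Utiralova \cite{U} determined their odd reflections, and Kannan \cite{Ka} gave a tensor product theorem. Coulembier \cite{C1} related their polynomial representations to the symmetric group, and raised the question of which $S_d$-modules arise in a tensor category. For the category $\Ver_4^+$, simple polynomial functors are classified in \cite{CH}. By \cite{CEO}, our statements about symmetric groups apply to every object of a Frobenius exact tensor category of moderate growth. We do not reach the higher Verlinde categories $\Ver_{p^n}$, for which see \cite{C2,C3}.

Section~\ref{S:GL} collects what we need about $GL(X)$, and \S\ref{S:hw} computes an odd reflection. In \S\ref{S:poly} we classify polynomial representations when $X$ has many trivial summands. The generalized Mullineux theorem and the full classification follow in \S\ref{S:mull}. Tilting modules and composition factors are the subject of \S\ref{S:tilt}.

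\vspace{2mm}
\noindent{\bf Acknowledgements.}
The plan of \S\S\ref{S:hw}--\ref{S:mull} is that of Brundan and Kujawa, who build on ideas of Serganova and on work of Donkin \cite{D2}. Lemma~\ref{odd} is a special case of the problem solved in \cite{U}; we prove it directly in the form we need. Lemma~\ref{bij} is modeled on the path realization of crystals in \cite{KMN}. The proof of Lemma~\ref{stack} is inspired by Kashiwara's extremal elements and by the skew RSK dynamics of \cite{IMS}. Restriction to Levi subgroups is used to bound support varieties in \cite{H}. The functor in the proof of Theorem~\ref{factors} is studied in \cite{BFRSW}, and tilting modules are applied to related questions in \cite{C3}.

\section{The group $GL(X)$}\label{S:GL}

The category $\Ver_p$ is the semisimplification of the category of finite dimensional $k[t]/(t^p)$-modules, with $t$ primitive. Its simple objects $L_1,\dots,L_{p-1}$ are the images of the Jordan blocks. Here $L_1=k$ is the unit object, $L_{p-1}$ is an odd line, and $L_a\otimes L_{p-1}\cong L_{p-a}$. For $a\ge2$ we have $S^jL_a=0$ when $j>p-a$.

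For $X\in\Ver_p$, the group scheme $G=GL(X)$ consists of the invertible elements of the scheme $Mat$ with coordinate algebra $S(X\otimes X^*)$. Suppose $L_a$ occurs $r_a$ times in $X$. Then $k[Mat]$ is the tensor product of the ordinary polynomial ring $k[\prod_aMat_{r_a}]$ with a local algebra of finite length, and a matrix is invertible exactly when its ordinary part is \cite[\S3]{V}. As in \cite{V}, representations are required to be compatible with the action of the fundamental group of $\Ver_p$. A representation is \emph{polynomial} if it is a subquotient of a direct sum of tensor powers of $X$.

Suppose first that $X=L_a$. The representation category of $GL(L_a)$ is the semisimplification of the category of tilting modules for $GL_a$, with $L_a$ as the natural module \cite{V,U}. So its irreducible polynomial representations $V_\mu$ are indexed by $\C_a$. For $\mu\in\C_a$ put $\mu_0=\mu_a+p-a$. We use the following known decompositions \cite{Ma,C1,GM,GW}:
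\begin{align}
L_a^{\otimes d}&\cong\bigoplus_{\mu\in\C_a,\ |\mu|=d}V_\mu\otimes D^\mu,\label{sw}\\
V_\mu\otimes S^jL_a&\cong\bigoplus_\nu V_\nu\qquad(0\le j\le p-a).\label{pieri}
\end{align}
The second sum is over $\nu$ with $|\nu|=|\mu|+j$ and $\mu_s\le\nu_s\le\mu_{s-1}$ for $1\le s\le a$. The Casimir tensor acts on a summand $V_\nu$ of $V_\mu\otimes L_a$ as the content (column minus row) of the node $\nu/\mu$.

Set $\beta_s(\mu)=\mu_s-s+1$ for $1\le s\le a$, and extend this to all $s\in\Z$ by $\beta_{s+a}=\beta_s-p$. The set $B(\mu)=\{\beta_s(\mu)\mid s\in\Z\}$ is a union of $a$ residue classes modulo $p$. Define
$$
z\mu=(\mu_0+1,\mu_1+1,\dots,\mu_{a-1}+1),
$$
so that $\beta_s(z\mu)=\beta_{s-1}(\mu)$ and $|z\mu|=|\mu|+p$. Then $B(\mu)=B(\nu)$ if and only if $\nu=z^n\mu$ for some $n\in\Z$. By (\ref{pieri}), the module $V_{z\emp}=S^{p-a}L_a\otimes\bigwedge^aL_a$ is invertible, and $V_{z\emp}\otimes V_\mu\cong V_{z\mu}$.

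Now let $X=L_{a_1}\oplus\dots\oplus L_{a_r}$ and $T=\prod_iGL(L_{a_i})$. A weight $\bmu$ of type $\ba$ gives an irreducible $T$-module $V_\bmu=V_{\mu^1}\boxtimes\dots\boxtimes V_{\mu^r}$. Its \emph{degree} is $\deg\bmu=(|\mu^1|,\dots,|\mu^r|)$, and degrees are compared in the dominance order. For $\bn\in\Z^r$ we write $z^\bn\bmu=(z^{n_1}\mu^1,\dots,z^{n_r}\mu^r)$. By (\ref{sw}),
\begin{equation}\label{tens}
X^{\otimes d}\cong\bigoplus_\bmu V_\bmu\otimes M^\bmu
\end{equation}
as a $T\times S_d$-module, summing over weights of total size $d$. The next lemma is a form of the Schur--Weyl duality in \cite{C1}.

\begin{lemma}\label{LY}
For each indecomposable $kS_d$-module $Y$ there is a polynomial $G$-module $L_Y(X)$ in which $V_\bmu$ occurs as many times as $Y$ occurs as a summand of $M^\bmu$. The non-zero $L_Y(X)$ are a complete set of pairwise non-isomorphic irreducible polynomial representations of degree $d$.
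\end{lemma}

\begin{proof}
Decompose each $M^\bmu$ in (\ref{tens}) to get $X^{\otimes d}=\bigoplus_YZ_Y\otimes Y$, where $Z_Y$ is a $T$-module with the stated multiplicities. The degree $d$ part of $k[Mat]$ is dual to the Schur algebra
$$
\underline{\operatorname{End}}(X^{\otimes d})^{S_d}=\bigoplus_{Y,Y'}\underline{\Hom}(Z_Y,Z_{Y'})\otimes\Hom_{S_d}(Y,Y').
$$
The non-isomorphisms $Y\to Y'$ span a nilpotent ideal with quotient $\prod_Y\underline{\operatorname{End}}(Z_Y)$. So the non-zero $Z_Y$ are pairwise non-isomorphic irreducible modules, and they are the composition factors of $X^{\otimes d}$. Take $L_Y(X)=Z_Y$.
\end{proof}

For $X=k^N$, the $M^\bmu$ are permutation modules, and the Young module $Y=Y^\lambda$ gives the irreducible $GL_N$-module $L(\lambda)$. If $\lambda$ is restricted, then $Y^\lambda$ is the projective cover $P_\lambda$ of $D_\lambda$ \cite{Ja}.

\section{Highest weights and odd reflections}\label{S:hw}

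Take an ordered decomposition $X=X_1\oplus\dots\oplus X_s$. Let $H=\prod_iGL(X_i)$, and let $U^+$ and $U^-$ be the upper and lower block unitriangular subgroups. The center of $H$ grades every representation by $\Z^s$.

\begin{lemma}\label{top}
An irreducible polynomial $G$-module $L$ has a largest degree. The component in that degree is irreducible over $H$, equals $L^{U^+}$, generates $L$ under $U^-$, and determines $L$ up to isomorphism.
\end{lemma}

\begin{proof}
By Gaussian elimination, $U^-\times H\times U^+$ is the open subscheme of $G$ on which a certain product of ordinary minors is invertible. This product is not a zero divisor, so restriction of functions is injective. Hence the submodule generated by a subobject is obtained by applying $U^+$, $H$ and $U^-$ in turn.

The graded $H$-module $L^{U^+}$ contains every component of maximal degree. Any irreducible $H$-submodule $L'$ of it generates $L$ under $U^-$. Therefore $L$ is the sum of $L'$ and components of strictly smaller degree. This proves all but the last claim. If $L_1$ and $L_2$ have isomorphic top components, then the diagonal copy generates a proper submodule of $L_1\oplus L_2$ mapping onto both factors, so $L_1\cong L_2$.
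\end{proof}

Taking $H=T$, we find that $L$ has a \emph{highest weight}, which occurs once and determines $L$. It depends on the ordering of the summands of $X$. To exchange two adjacent summands, merge them into one block and apply Lemma~\ref{top}; this reduces the problem to the case of two summands. Lemmas~\ref{LY} and~\ref{top} also give a truncation principle.

\begin{lemma}\label{trunc}
We have $L_Y(X)\ne0$ if and only if $L_Y(X\oplus X')$ is non-zero and its highest weight is empty on the summands of $X'$. The two highest weights then agree on $X$.\qed
\end{lemma}

For $n\in\Z$ and $\mu\in\C_a$, define $n*\mu\in\C_a$ by
$$
(n*\mu)_s=\min\bigl(\mu_{s-1},\ \mu_s+[n-\beta_s(\mu)]\bigr)\qquad(1\le s\le a),
$$
where $[x]\in\{0,\dots,p-1\}$ is the residue of $x$. In words, we add to $\mu$ the largest strip allowed by (\ref{pieri}) that has no node of content $\equiv n\pmod p$.

\begin{lemma}\label{odd}
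Let $a\ge2$, and let $L$ be an irreducible polynomial representation of $GL(k\oplus L_a)$ with highest weight $(n,\mu)$. Its highest weight for the ordering $L_a\oplus k$ is $(n*\mu,\ n+|\mu|-|n*\mu|)$.
\end{lemma}

\begin{proof}
Put $W=L_a$, and let $L[j]$ be the component of degree $(n-j,|\mu|+j)$. The coordinate algebras of $U^\pm$ vanish in degrees above $p-a$, so these groups act through their Lie algebras. By Lemma~\ref{top}, $L[j]=0$ for $j>p-a$, and for $j\le p-a$ the Lie algebra action gives $GL(W)$-maps
$$
f^j:V_\mu\otimes S^jW\twoheadrightarrow L[j],\qquad e:L[j]\hookrightarrow L[j-1]\otimes W\quad(j\ge1).
$$
We identify $S^jW$ with the symmetric tensors, as $j<p$.

To compute $e\circ f^j$ we use index notation. The calculation involves only the commutation relations of $\mathfrak{gl}(k\oplus W)$, so it is valid in any symmetric tensor category. Write $e_s=E_{0s}$ and $f_s=E_{s0}$, so that $[e_s,f_t]=\delta_{st}E_{00}-E_{ts}$ and $e(v)=\sum_se_sv\otimes w_s$. For $u$ in $L[0]=V_\mu$ we get
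$$
e(f_{t_1}\cdots f_{t_j}u)=\sum_{h=1}^j\Bigl((n-j+1)F_hu\otimes w_{t_h}-\sum_sF_hE_{t_hs}u\otimes w_s\Bigr),
$$
where $F_h$ is the product with $f_{t_h}$ omitted. Let $x_h$ be the Casimir tensor between $V_\mu\otimes W^{\otimes(h-1)}$ and the $h$th copy of $W$. Between two copies of $W$ the Casimir tensor is the flip. So the formula says that $e\circ f^j=j\,(f^{j-1}\otimes1)(n-x_j)$ on symmetric tensors. Since $x_j$ commutes with $S_{j-1}$, we can iterate and obtain
$$
e^j\circ f^j=j!\,(n-x_1)\cdots(n-x_j).
$$
On the summand $V_\nu$ of (\ref{pieri}), this is the scalar $j!\prod(n-c)$, where $c$ runs over the contents of $\nu/\mu$. Thus $L[j]$ is the sum of those $V_\nu$ for which $\nu/\mu$ has no node of content $\equiv n$. The last non-zero component is therefore $V_{n*\mu}$, as required.
\end{proof}

The operation $*$ has a simple description on the sets $B(\mu)$. Let $y$ be the least element of $B(\mu)$ with $y\ge n+1$. Each $\beta_s(\mu)$ moves up to $\beta_{s-1}(\mu)-1$, unless it is stopped at a number $\equiv n$. Hence
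\begin{equation}\label{beads}
\begin{aligned}
B(n*\mu)+1&=\bigl(B(\mu)\setminus(y+p\Z)\bigr)\cup(n+1+p\Z),\\
|n*\mu|-|\mu|&=p-a-(y-n-1).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{period}
(n+p)*\mu=n*\mu,\qquad n*z\mu=z(n*\mu),\qquad 0*\mu=\mu\iff B(\mu)=B(\emp).
\end{equation}

\section{Polynomial representations in the stable range}\label{S:poly}

Call $\bn\in\Z^r$ \emph{dominant} for the type $\ba$ if $n_i\ge n_j$ whenever $i<j$ and $a_i=a_j$. By the \emph{leading term} of a $G$-module we mean its component of lexicographically largest degree. Leading terms multiply under tensor products. If a polynomial module has leading term $V_\bmu$, then one of its composition factors has highest weight $\bmu$.

\begin{lemma}\label{frob}
For every dominant $\bn\ge0$ there is a polynomial $G$-module with leading term $V_{z^\bn\emp}$. For $\bn=(1,\dots,1)$ it can be chosen invertible.
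\end{lemma}

\begin{proof}
Fix $a$. The hook $\theta=(p-a+1,1^{a-1})$ is the element $z\emp$ of $\C_a$, and it lies in no other $\C_b$. It is not a $p$-core, so the $kS_p$-module $Y=D^\theta$ is not projective. In total size $p$, the module $M^\bmu$ is projective if $\bmu$ has two non-empty components, and it is irreducible otherwise. So by Lemma~\ref{LY}, the $T$-module underlying $\Theta_a=L_Y(X)$ is the sum of $r_a$ invertible modules, namely a copy of $V_{z\emp}$ in each position $i$ with $a_i=a$.

These lines all have the same parity. Take the $j$th exterior power of $\Theta_a$ if they are even, and the $j$th symmetric power if they are odd. For $j\le r_a$, the result has as leading term the weight with $z\emp$ in the first $j$ such positions. For $j=r_a$ it is invertible. Tensor products of these modules give the lemma.
\end{proof}

For supergroups, the next theorem is due to Donkin \cite{D2}.

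\begin{theorem}\label{stable}
Let $X=k^N\oplus L_{b_1}\oplus\dots\oplus L_{b_q}$, with all $b_i\ge2$ and $N>d$. The highest weights of the irreducible polynomial representations of degree $d$ are exactly the
$$
(\tau_1,\dots,\tau_N;\ z^{n_1}\emp,\dots,z^{n_q}\emp),
$$
where $\tau$ is a partition, $\bn\ge0$ is dominant for $(b_1,\dots,b_q)$, and $|\tau|+p\sum_in_i=d$.
\end{theorem}

\begin{proof}
For $j\le N$, the module $\bigwedge^jX$ has leading term $(1^j,0^{N-j};\emp,\dots,\emp)$. Tensoring these with the modules of Lemma~\ref{frob} shows that all the listed weights occur.

Conversely, let $(\tau;\mu^1,\dots,\mu^q)$ be the highest weight of a polynomial module. The group $G(k)$ can interchange isomorphic summands of $X$. Hence $\tau$ is a partition, and $|\mu^i|\ge|\mu^j|$ whenever $i<j$ and $b_i=b_j$. As $N>d$, we have $\tau_N=0$. Use Lemma~\ref{odd} to move the last trivial summand to the right, past $L_{b_1},\dots,L_{b_q}$ in turn. Its entry never increases and cannot become negative, so it stays $0$. Thus $0*\mu^i=\mu^i$ for every $i$. By (\ref{period}), $\mu^i=z^{n_i}\emp$, and $|\mu^i|=pn_i$ shows that $\bn$ is non-negative and dominant.
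\end{proof}

\section{The generalized Mullineux theorem}\label{S:mull}

Let $\RP$ be the set of all restricted partitions. Take $\lambda\in\RP$ and $1\le a\le p-1$. We read the rows of $\lambda$ from the bottom up: put $\mu^{(i)}=\emp\in\C_a$ for $i\gg0$, and
$$
\mu^{(i-1)}=\lambda_i*\mu^{(i)},\qquad\kappa_i=\lambda_i+|\mu^{(i)}|-|\mu^{(i-1)}|.
$$
Define
$$
j_a(\lambda)=\mu^{(0)}\in\C_a,\qquad\jx_a(\lambda)=(\kappa_1,\kappa_2,\dots).
$$
For example, let $p=5$, $a=2$ and $\lambda=(5,4,3^2,1^2)$. The successive non-empty $\mu^{(i)}$ are $(1)$, $(1,1)$, $(3,1)$, $(3,3)$, $(4,3)$, $(5,4)$. So $j_2(\lambda)=(5,4)$ and $\jx_2(\lambda)=(3^2,1^2)$.

For $a=1$ we have $\mu^{(i-1)}=(\lambda_i)$. Thus $j_1(\lambda)=(\lambda_1)$, and $\jx_1$ is first row removal. For $a=p-1$, row $i$ loses no node if $\lambda_i+|\mu^{(i)}|\equiv0\pmod p$, and one node otherwise. By \cite[Lemma 6.2]{BKu}, $\jx_{p-1}$ is therefore Xu's operator. Xu's combinatorial theorem \cite{X}, \cite[Theorem 6.1]{BKu} states that
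\begin{equation}\label{xu}
\mx(\lambda)_i=\bigl|j_{p-1}(\jx_{p-1}^{\,i-1}(\lambda))\bigr|.
\end{equation}

Let $\mathscr B_a$ be the set of all unions of $a$ residue classes modulo $p$.

\begin{lemma}\label{bij}
The map $\lambda\mapsto(B(j_a(\lambda)),\jx_a(\lambda))$ is a bijection $\RP\to\mathscr B_a\times\RP$.
\end{lemma}

\begin{proof}
Put $x_i=\lambda_i-i+1$, $y_i=\kappa_i-i+1+p-a$ and $B_i=B(\mu^{(i)})-i$. By (\ref{beads}), $y_i$ is the least element of $B_i$ with $y_i\ge x_i$. Moreover, $B_{i-1}$ is obtained from $B_i$ by replacing the class of $y_i$ with the class of $x_i$.

As $\lambda$ is restricted, $x_i<x_{i-1}\le x_i+p$. The set $B_{i-1}$ contains $x_i+p$ and misses the interval $(x_i,y_i]$. Hence $y_i<y_{i-1}\le x_i+p\le y_i+p$. Since $\kappa_i=0$ for $i\gg0$, this shows that $\kappa\in\RP$.

Each step is reversible: $x_i$ is the largest element of $B_{i-1}$ with $x_i\le y_i$, and $B_i$ is obtained from $B_{i-1}$ by replacing the class of $x_i$ with the class of $y_i$. So the map is injective.

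For surjectivity, run these reverse steps starting from any $B_0\in\mathscr B_a$ and $\kappa\in\RP$. The set $B_i$ contains $y_i-p$ and misses $[x_i,y_i)$, so $x_i-p\le x_{i+1}<x_i$. For large $i$ we have $y_{i+1}=y_i-1$. If $B_i$ contains $y_i,\dots,y_i+t-1$ with $t<a$, then $x_{i+1}$ lies in none of these $t$ classes, and so $B_{i+1}$ contains $y_{i+1},\dots,y_{i+1}+t$. It follows that eventually $B_i=B(\emp)-i$ and $x_{i+1}=-i$. Thus the $x_i$ come from a restricted partition, and it maps to $(B_0,\kappa)$.
\end{proof}

For a type $\ba$, define
$$
\jx_\ba=\jx_{a_r}\cdots\jx_{a_1},\qquad j_\ba(\lambda)=(\mu^1,\dots,\mu^r),\quad\mu^i=j_{a_i}(\jx_{a_{i-1}}\cdots\jx_{a_1}(\lambda)).
$$
The last non-zero row of $\lambda$ always loses a node under $\jx_a$. Hence $\jx_\ba(\lambda)=\emp$ whenever $r\ge|\lambda|$.

\begin{lemma}\label{trans}
Let $X$ have type $\ba$ and let $N>d$. The highest weights of the irreducible polynomial representations of $GL(X\oplus k^N)$ of degree $d$ are exactly the weights
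$$
\bigl(z^\bn j_\ba(\lambda);\ \jx_\ba(\lambda)+p\nu\bigr)
$$
of total size $d$, where $\lambda\in\RP$ and $(\bn,\nu)\ge0$ is dominant for the type $(\ba,1^N)$. The module $L_{P_\lambda}(X\oplus k^N)$ is the one with $\bn=0$ and $\nu=0$.
\end{lemma}

\begin{proof}
Start from the ordering in which all trivial summands come first, followed by the other summands in their given order. By Theorem~\ref{stable}, the trivial summands carry a partition, which is uniquely $\lambda+p\sigma$ with $\lambda\in\RP$ and $\sigma$ a partition. Each remaining summand $L_{a_i}$ carries some $z^{n_i}\emp$. By Lemma~\ref{trunc}, $L_{P_\lambda}$ corresponds to $\sigma=0$ and all $n_i=0$.

Now put the summands of $X$ into place one at a time. Suppose that before step $i$, the trivial summands not yet placed carry $\kappa+p\sigma'$ with $\kappa\in\RP$. If $a_i=1$, the first of them is already in position $i$. It carries $z^{\sigma'_1}j_1(\kappa)$, so we set $n_i=\sigma_1'$, and the rest carry $\jx_1(\kappa)+p(\sigma'_2,\sigma_3',\dots)$. If $a_i\ge2$, move $L_{a_i}$ to the left past all of them. By Lemma~\ref{odd} and (\ref{period}), it then carries $z^{n_i}j_{a_i}(\kappa)$, while they carry $\jx_{a_i}(\kappa)+p\sigma'$. After $r$ steps we reach the stated weight. The conditions on $\sigma$ and the $n_i$ in Theorem~\ref{stable} become the conditions on $(\bn,\nu)$.
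\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{mull}
Let $\lambda\in\RP$ and let $\ba$ be any type. Then $P_\lambda$ is a summand of $M^\bnu$ for some weight $\bnu$ of type $\ba$ if and only if $\jx_\ba(\lambda)=\emp$. In that case, put $\bmu=j_\ba(\lambda)$. Then $P_\lambda$ occurs exactly once as a summand of $M^\bmu$, and every other $M^\bnu$ with a summand $P_\lambda$ has $\deg\bnu<\deg\bmu$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{trunc} and~\ref{trans}, $L_{P_\lambda}(X)$ is non-zero if and only if $\jx_\ba(\lambda)=\emp$, and its highest weight is then $j_\ba(\lambda)$. Now apply Lemma~\ref{LY}.
\end{proof}

Part (i) of the following corollary is the Mullineux conjecture. Part (iii) generalizes the identity $\mx\jx_{p-1}=\jx_1\mx$ of Bessenrodt, Olsson and Xu \cite{BOX}.

\begin{corollary}
For $\lambda\in\RP$ and $1\le a,b\le p-1$:
\begin{itemize}
\item[(i)] $D_\lambda\otimes\sgn\cong D_{\mx(\lambda)}$;
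\item[(ii)] $\jx_a\jx_b(\lambda)=\jx_b\jx_a(\lambda)$;
\item[(iii)] $\mx\jx_a(\lambda)=\jx_{p-a}\mx(\lambda)$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $d=|\lambda|$. For the type $\ba=((p-1)^d)$, the module $M^\bnu\otimes\sgn$ is the permutation module of shape $\deg\bnu$. So by Theorem~\ref{mull}, $P_\lambda\otimes\sgn$ is the Young module labeled by $\deg j_\ba(\lambda)$. This is $\mx(\lambda)$ by (\ref{xu}), proving (i).

For (ii), take the top component of $L_{P_\lambda}(L_a\oplus L_b\oplus k^N)$ with respect to $GL(L_a\oplus L_b)\times GL_N$. By Lemma~\ref{trans}, both sides equal its highest weight for $GL_N$.

For (iii), note that $L_a\otimes L_{p-1}\cong L_{p-a}$ and (\ref{sw}) show that tensoring with $\sgn$ matches the $D^\mu$ for $\mu\in\C_a$ with those for $\mu\in\C_{p-a}$. So the label of $P_\lambda$ in type $(a,1^d)$ has the same degree as the label of $P_{\mx(\lambda)}$ in type $(p-a,(p-1)^d)$. Omitting the first entries gives $\jx_a(\lambda)=\mx\jx_{p-a}\mx(\lambda)$.
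\end{proof}

We turn to the classification. By $r$ applications of Lemma~\ref{bij}, every weight of type $\ba$ can be written uniquely as
\begin{equation}\label{nf}
\bmu=z^\bn j_\ba(\lambda),\qquad\lambda\in\RP,\quad\jx_\ba(\lambda)=\emp,\quad\bn\in\Z^r.
\end{equation}
One finds $\lambda$ by running the reverse steps in that proof, starting from $\emp$ and using $B(\mu^r),\dots,B(\mu^1)$ in turn.

\begin{theorem}\label{hook}
Let $X=L_{a_1}\oplus\dots\oplus L_{a_r}$. The weight (\ref{nf}) is the highest weight of an irreducible polynomial representation of $GL(X)$ if and only if $\bn$ is non-negative and dominant. These weights also label the indecomposable summands of the modules $M^\bnu$ of type $\ba$. The projective summands are those with $\bn=0$, and there are $\prod_i\binom p{a_i}$ of them in all degrees together.
\end{theorem}

\begin{proof}
By Lemma~\ref{trunc}, we must select the weights in Lemma~\ref{trans} with $\jx_\ba(\lambda)=\emp$ and $\nu=0$. This gives the first statement. The others follow from Lemma~\ref{LY}, Theorem~\ref{mull} and Lemma~\ref{bij}.
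\end{proof}

Take $\ba=(1^m,(p-1)^n)$ and let $t=(|\mu^{m+1}|,\dots,|\mu^{m+n}|)$. The conditions in the last $n$ positions say that $t$ is a partition. Then $\jx_1^m(\lambda)=\mx(t^0)$, where $t^0$ is the restricted part of $t$. The conditions in the first $m$ positions say that $\mu^1\ge\dots\ge\mu^m\ge\mx(t^0)_1$. This is \cite[Theorem 6.5]{BKu}.

Allowing negative parts in the $\mu^i$, the normal form (\ref{nf}) and Lemma~\ref{top} extend to arbitrary representations.

\begin{corollary}\label{all}
The weight (\ref{nf}) is the highest weight of an irreducible representation of $GL(X)$ if and only if $\bn$ is dominant.
\end{corollary}

\begin{proof}
Let $\delta$ be the invertible module of Lemma~\ref{frob}. Modulo nilpotents, its matrix coefficient is the function $\prod_a\det^p$ on $\prod_aMat_{r_a}$. So $k[G]$ is the localization of $k[Mat]$ at this coefficient. Every irreducible representation therefore becomes polynomial after tensoring with a power of $\delta$. Tensoring with $\delta$ adds $1$ to each $n_i$.
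\end{proof}

\begin{remark}
This condition is stronger than dominance of $\deg\bmu$, which is the condition given in the arXiv version of \cite{V}. We have not used that part of \cite{V}. For an example, take $X=L_a\oplus L_a$ with $2\le a\le p-2$, and $\bmu=((1),(1))$. Since $\jx_a$ kills both partitions of $2$, we get $n_1<0=n_2$. One can also see directly that $\bmu$ is not a highest weight. By symmetry, such a module would be concentrated in degree $(1,1)$. Then $U^\pm$ would act trivially, and hence so would both copies of $\mathfrak{sl}(L_a)$, a contradiction.
\end{remark}

\section{Tilting modules and composition factors}\label{S:tilt}

Until Theorem~\ref{factors}, $p$ may be any prime. Let $V$ be the natural $GL_m$-module, and let $T(\lambda)$ be the indecomposable tilting module of highest weight $\lambda$. For a $GL_m$-module $M$, let $\V(M)$ be the set of $e\in\mathfrak{gl}_m$ with $e^p=0$ such that $M$ is not free over $k[t]/(t^p)$, with $t$ acting as $e$. This is the support variety of $M$ over the first Frobenius kernel \cite{FP}. It is closed and stable under conjugation. It is unchanged by duality, and can only shrink on taking summands or tensoring with another module. Let $\mathcal O_\pi$ be the nilpotent orbit of Jordan type $\pi$.

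Encode a dominant weight $\lambda$ by its set of \emph{beads}
$$
A=A(\lambda)=\{\lambda_i-i+1\mid1\le i\le m\},
$$
and write $\V(A)=\V(T(\lambda))$. A \emph{window} is a set of $p$ consecutive integers. Let $c_h(A)$ be the largest number of beads that can be covered by $h$ windows. Both $\V(A)$ and $c_h(A)$ are invariant under translation of $A$ and under $A\mapsto-A$.

For $i\in\Z$, the $i$th \emph{runner} is $R_i=\{t\in\Z\mid i+tp\in A\}$, and we call $t$ the \emph{level} of the bead $i+tp$. Put
$$
g_i(t)=|R_{i+1}\cap[t,\infty)|-|R_i\cap[t,\infty)|.
$$
The bead $x=i+1+tp$ is \emph{normal} if $g_i(t)>g_i(t')$ for all $t'>t$. Equivalently, for each $u\ge0$ there are more beads among $x,x+p,\dots,x+up$ than among $x-1,x-1+p,\dots,x-1+up$. Runner $i+1$ has exactly $\max g_i$ normal beads. For $x$ normal, let $A^-=A(\lambda^-)$ be obtained by replacing $x$ with $x-1$. We need two known results.

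\begin{itemize}
\item[(a)] \emph{$T(\lambda)$ is a summand of $T(\lambda^-)\otimes V$.} To see this, twist by a determinant so that both weights are partitions. By \cite[Theorem D]{BKl}, the multiplicity in question equals the multiplicity of $L((\lambda^-)')$ in the restriction of $L(\lambda')$ from $GL_N$ to $GL_{N-1}$, for large $N$. This is non-zero by Kleshchev's branching rule for normal nodes \cite{K1}.
\item[(b)] \emph{The Weyl module $\Delta(\lambda)$ has support variety $\overline{\mathcal O_\pi}$, where $\pi$ is conjugate to the partition formed by $|R_1|,\dots,|R_p|$.} This is \cite[Theorem 6.2.1]{NPV}; all primes are good in type $A$.
\end{itemize}

Let $E_iA$ be obtained from $A$ by moving all normal beads on runner $i+1$ down by $1$. This is a maximal power of a crystal operator.

\begin{lemma}\label{inv}
We have $\V(E_iA)=\V(A)$ and $c_h(E_iA)=c_h(A)$.
\end{lemma}

\begin{proof}
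Let $x$ be normal. By (a), $\V(A)\subseteq\V(A^-)$. We claim that also $c_h(A)\le c_h(A^-)$. Choose $h$ disjoint windows covering $c_h(A)$ beads. They cover as many beads of $A^-$, unless $x$ is covered and $x-1$ is not. In that case $x$ begins a maximal run $[x,x+up-1]$ of $u\ge1$ adjacent windows.

If $x-1+sp\notin A$ for some $1\le s\le u$, slide the lowest $s$ windows of the run down by $1$. This covers $x-1$ and uncovers no bead. Otherwise, normality forces $x+up\in A$, and we slide the whole run up by $1$. This covers $x+up$ and uncovers only $x$. Either way, $c_h(A)$ beads of $A^-$ are covered, proving the claim.

Now let $x=i+1+tp$ be the lowest normal bead on its runner, so that $g_i(t)=\max g_i$. Then $1-x$ is normal in $-A^-$, and moving it down gives $-A$. So the reverse inclusion and inequality hold as well. The normal beads of $A^-$ on this runner are the other normal beads of $A$, and we repeat until none is left.
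\end{proof}

The $j$th \emph{row} of $A$ consists of the $j$th highest bead in each residue class modulo $p$ that has at least $j$ beads. Call $A$ \emph{stacked} if each of its rows lies in a window. A \emph{descendant} of $A$ is a set obtained from it by a sequence of translations and operators $E_i$.

\begin{lemma}\label{stack}
Every finite set $A\subset\Z$ has a stacked descendant.
\end{lemma}

\begin{proof}
The operator $E_i$ moves $\varepsilon=\max g_i\ge\max(0,|R_{i+1}|-|R_i|)$ beads. It therefore does not decrease $\sum_{i=1}^p|R_i|^2$, and it preserves this sum only when $\varepsilon=\max(0,|R_{i+1}|-|R_i|)$. Passing to a descendant with the largest sum, we may assume $A$ is \emph{stable}, meaning that all its descendants have the same multiset of runner sizes. For a stable set:
\begin{itemize}
\item[(1)] $E_i$ arranges $|R_i|$ and $|R_{i+1}|$ in decreasing order;
\item[(2)] if $|R_i|\ge|R_{i+1}|>0$, then $g_i\le0$, so $\max R_i\ge\max R_{i+1}$.
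\end{itemize}
We argue by induction on $|A|$ for stable sets, the empty set being trivial.

\vspace{1mm}
\noindent{\bf Claim 1.} \emph{Some descendant of $A$ has its first row in a window.}
\vspace{1mm}

By (1), we may assume $|R_1|\ge\dots\ge|R_a|>0$, with $R_{a+1},\dots,R_p$ empty. If $R_i$ is empty, then $E_i$ moves every bead of runner $i+1$. So we can slide runners $1,\dots,a-1$ in turn down past the $p-a$ empty runners, and then translate by $p-a+1$. The effect is
$$
(R_1,\dots,R_a)\mapsto(R_a+1,R_1,\dots,R_{a-1}).
$$
Next apply $E_1,\dots,E_{a-1}$ in this order. By (1) this restores the original sizes, and it changes no levels. The whole round raises the levels of the beads in $R_a$ by $1$ and keeps the other levels.

If we repeat the round indefinitely, the sum of the levels tends to infinity. So the top level $t$ must increase during some round. At the start of that round we have $t\in R_a$. By (2), $t\in R_1,\dots,R_a$, and the first row is $\{1,\dots,a\}+tp$. This proves Claim 1.

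\vspace{1mm}
\noindent{\bf Claim 2.} \emph{Suppose the first row of $A$ lies in a window, and let $A'$ be the rest of $A$. Then the first row of $E_iA$ lies in a window, and the rest of $E_iA$ is $E_iA'$.}
\vspace{1mm}

If $R_{i+1}$ is empty, nothing moves. If $R_i$ is empty, every bead on runner $i+1$ moves. One bead of the first row then drops by $1$ into an unoccupied residue class, so the row still lies in a window. Suppose finally that both runners are non-empty, with top levels $u=\max R_i$ and $v=\max R_{i+1}$. The top beads lie in a common window, so $u\ge v$. The functions $g_i$ for $A$ and for $A'$ then agree at levels $t\le v$, and both are $\le0$ at levels $t\ge v$. Hence $A$ and $A'$ have the same normal beads on runner $i+1$, all at levels below $v$. So the first row is unchanged, and Claim 2 follows.

\vspace{1mm}
Replace $A$ by the descendant from Claim 1. By Claim 2, removing the first row commutes with passing to descendants. It lowers each non-zero runner size by $1$, so $A'$ is stable. By induction some sequence of moves makes $A'$ stacked, and the same sequence makes $A$ stacked.
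\end{proof}

\begin{theorem}\label{cooper}
Let $p$ be any prime and $\lambda$ any dominant weight of $GL_m$. The numbers $\pi_h=c_h(A(\lambda))-c_{h-1}(A(\lambda))$ form a partition $\pi$ of $m$, and
$$
\V(T(\lambda))=\overline{\mathcal O_\pi}.
$$
\end{theorem}

\begin{proof}
By Lemmas~\ref{inv} and~\ref{stack}, we may assume that $A=A(\lambda)$ is stacked. Let $A_1,A_2,\dots$ be its rows. Their sizes form the partition conjugate to the runner sizes. A window meets each residue class once, so
$$
c_h(A)\le\sum_{i=1}^p\min(h,|R_i|)=|A_1|+\dots+|A_h|.
$$
Equality holds because each row lies in a window. Hence $\pi_h=|A_h|$.

By the linkage principle, every Weyl factor of $T(\lambda)$ has the same runner sizes as $\lambda$. An extension of free modules is free, so (b) gives $\V(T(\lambda))\subseteq\overline{\mathcal O_\pi}$.

For the other inclusion, note that $\max A_{h+1}\le\max A_h-p<\min A_h$. So the rows are consecutive segments of $A$, and they define a standard Levi subgroup $H=\prod_hGL_{\pi_h}$. The restriction of $T(\lambda)$ to $H$ has the tilting module $T_H(\lambda)$ as a summand \cite{D1}. Beads in the same row differ by less than $p$, so $\lambda$ lies in the fundamental alcove for $H$. Thus $T_H(\lambda)$ is a Weyl module, and its dimension is prime to $p$ by Weyl's formula. It is therefore not free for a regular nilpotent element of $\operatorname{Lie}H$. Such an element has Jordan type $\pi$, so $\overline{\mathcal O_\pi}\subseteq\V(T(\lambda))$.
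\end{proof}

Order $A(\lambda)$ by declaring $x\succ y$ if $x-y\ge p$. Cooper's conjecture \cite{Co,H} is that $\V(T(\lambda))=\overline{\mathcal O_{s(\lambda)'}}$, where $s(\lambda)$ is Shi's partition, recording the largest unions of chains in this order. The antichains are precisely the subsets lying in a window. So $s(\lambda)'=\pi$ by Greene's theorem \cite{Gr}, and Theorem~\ref{cooper} is the conjectured statement.

It remains to return to the symmetric group.

\begin{theorem}\label{factors}
Let $\ba=(a_1\ge\dots\ge a_r)$ be a type, let $m=a_1+\dots+a_r$, and let $\lambda$ be a $p$-regular partition. Then $D^\lambda$ is a composition factor of $M^\bmu$ for some weight $\bmu$ of type $\ba$ if and only if $\lambda$ has at most $m$ parts and
$$
c_h\bigl(\{\lambda_i-i+1\mid1\le i\le m\}\bigr)\ge a_1+\dots+a_h\qquad(1\le h\le r).
$$
\end{theorem}

\begin{proof}
Let $d=|\lambda|$, and let $\epsilon\in kS_d$ be a primitive idempotent belonging to $D^\lambda$. By (\ref{tens}), $D^\lambda$ occurs in some $M^\bmu$ if and only if $\epsilon X^{\otimes d}\ne0$.

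Choose a nilpotent $e\in\mathfrak{gl}_m$ of Jordan type $\ba$. Restriction to $k[t]/(t^p)$ along $e$, followed by semisimplification, is a linear symmetric monoidal functor from $GL_m$-modules to $\Ver_p$. It kills exactly the modules that are free for $e$. It sends $V$ to $X$, and hence $\epsilon V^{\otimes d}$ to $\epsilon X^{\otimes d}$.

Now $\epsilon V^{\otimes d}$ is $T(\lambda)$ if $\lambda$ has at most $m$ parts, and is zero otherwise \cite{Ma,BKl}. So the condition is that $\lambda$ has at most $m$ parts and $e\in\V(T(\lambda))$. By Theorem~\ref{cooper}, the latter means that $\pi$ dominates $\ba$, which is the stated system of inequalities.
\end{proof}

For the superspace $k^{m|n}$, the type is $((p-1)^n,1^m)$. Since $\pi$ is a partition, the inequality for $h=n$ implies all the others. This gives the criterion stated in the introduction.

\end{document}
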